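\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{org}{Organization}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\bH{\mathbb{H}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\fs{\mathfrak{s}}
\def\ft{\mathfrak{t}}
\def\fu{\mathfrak{u}}
\def\bI{\mathbf{I}}
\def\bQ{\mathbf{Q}}
\def\bX{\mathbf{X}}
\def\sU{\mathsf{U}}
\def\gr{\operatorname{gr}}
\def\sh{\operatorname{sh}}
\def\lk{\operatorname{lk}}
\def\tr{\operatorname{tr}}
\numberwithin{equation}{section}

\title[A summand of knots with trivial Alexander polynomial]{A $\Z^\infty\oplus\Z_2^\infty$ summand of knots with trivial Alexander polynomial}
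\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The group $\cC_{TS}$ of smooth concordance classes of topologically slice knots is known to have a $\Z^\infty$ summand, and Hedden-Kim-Livingston conjectured that it has a $\Z_2^\infty$ summand. We show that it has a $\Z^\infty\oplus\Z_2^\infty$ summand generated by knots with Alexander polynomial one. The proof uses the knot Floer complex of the lift of a knot to its double branched cover.
\end{abstract}

\maketitle

\section{Introduction}

Knots in $S^3$, taken up to smooth concordance, form an abelian group $\cC$ under connected sum. Levine \cite{Levine69} mapped $\cC$ onto $\Z^\infty\oplus\Z_2^\infty\oplus\Z_4^\infty$. The kernel of his map contains the subgroup $\cC_{TS}$ of topologically slice knots. By Freedman's theorem \cite{FQ}, $\cC_{TS}$ in turn contains the subgroup $\cC_\Delta$ of classes represented by knots with Alexander polynomial one.

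Endo \cite{Endo} found a $\Z^\infty$ subgroup of $\cC_{TS}$. The main theorem of Hom's paper \cite{Hom} is that $\cC_{TS}$ has a $\Z^\infty$ \emph{summand}. The original argument had a gap \cite{HomCorr}, and proofs were given by Ozsv\'ath-Stipsicz-Szab\'o \cite{OSS} and Dai-Hom-Stoffregen-Truong \cite{DHST}. Kim-Park \cite{KimPark} then found such a summand inside $\cC_\Delta$.

Torsion has been harder to reach. Hedden-Kim-Livingston \cite{HKL} constructed a $\Z_2^\infty$ subgroup of $\cC_{TS}$ and conjectured that there is a $\Z_2^\infty$ summand. Their obstruction needs homology in the double branched cover, and their subgroup meets $\cC_\Delta$ trivially. Boyle-Chen \cite{BC} found knots of order two with determinant one, and Kang-Park \cite{KangPark} defined a $\Z_2$-valued homomorphism on the torsion of $\cC$ using involutive knot Floer homology. We prove the following.

\begin{Theorem}\label{thm:main}
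The group $\cC$ has a summand isomorphic to $\Z^\infty\oplus\Z_2^\infty$ that is contained in $\cC_\Delta$. Its torsion subgroup has a basis of strongly negative amphichiral knots with Alexander polynomial one.
\end{Theorem}

\noindent A summand of $\cC$ is a summand of every subgroup containing it, so the conjecture of \cite{HKL} follows.

\begin{Corollary}
Each of $\cC_\Delta$, $\cC_{TS}$ and the kernel of Levine's homomorphism has a summand isomorphic to $\Z^\infty\oplus\Z_2^\infty$.
\end{Corollary}

The free part of our summand is that of Kim-Park, and the new content is the torsion part. We do not determine the complement. In particular, we do not decide whether $\cC_{TS}$ is itself isomorphic to $\Z^\infty\oplus\Z_2^\infty$.

Strongly negative amphichiral knots are rationally slice \cite{Kawauchi}, so their own knot Floer complexes are locally trivial. Following \cite{GRS,ACS}, we use the lift of the knot to the double branched cover. To split off elements of order two, we need an obstruction to divisibility by two. It comes from changing coefficients to the ring
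\[ S=\F[\xi,\eta]/(\xi^2+\eta^2),\qquad \F=\Z_2. \]
We grade $S$ by $\Q\oplus\Z_2$, with $\xi$ in degree $(1,0)$ and $\eta$ in degree $(1,1)$, and call the two coordinates \emph{weight} and \emph{parity}. Every nonzero homogeneous element of $S[\xi^{-1}]$ is invertible, and those of positive weight lie in $S$. The element $\omega=\eta/\xi$ has degree $(0,1)$ and square one.

\begin{definition}
Fix an odd integer $k\geq3$. An \emph{$S$-complex} is a finitely generated free graded $S$-module, with a differential of degree $(k/2,0)$, whose homology becomes free of rank one when $\xi$ is inverted. A \emph{local map} is a degree-preserving chain map inducing an isomorphism on this localized homology. Two complexes are \emph{locally equivalent} if there are local maps in both directions.
\end{definition}

\noindent As in \cite{DHST}, the local equivalence classes form an abelian group $\cL_k$ under tensor product. The trace and cotrace maps show that the dual $D^*$ is inverse to $D$. The module $\omega S$, with zero differential, is an $S$-complex.

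\begin{proposition}\label{prop:odd}
The class $[\omega S]$ is not divisible by two in $\cL_k$.
\end{proposition}

We will define homomorphisms $\Phi_k\colon\cC\to\cL_k$ and, for each odd multiple $k$ of $3$, construct a strongly negative amphichiral knot $K_k$ with
\[ \Delta_{K_k}=1\qquad\text{and}\qquad \Phi_k(K_k)=[\omega S]. \]
The construction begins with a sum of trefoils and figure-eight knots, and kills its Alexander module by symmetric pairs of crossing changes. When the crossing circles are sufficiently knotted, the new complex is bounded by the old complexes in the various spin$^c$ structures, with grading shifts determined by a definite lattice. We choose the lattice so that only two mutually dual complexes matter. Both become locally equivalent to $\omega S$ over $S$.

We first prove the proposition. The use of a smallest representative is modeled on the connected complex of \cite{HHL}.

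\begin{proof}[Proof of Proposition \ref{prop:odd}]
Suppose $2[D]=[\omega S]$, and take $D$ of least rank in its class. There are local maps $f\colon D\to D^*\otimes\omega S$ and $g\colon D^*\otimes\omega S\to D$. Since $D$ has finitely many degree-preserving endomorphisms, some power of $gf$ is idempotent. Its image is a graded summand of $D$, hence free, and is locally equivalent to $D$. By minimality the image is all of $D$. Thus $f$ is a split injection between modules of equal rank, and so is an isomorphism.

It follows that $D$ has as many generators of even parity as of odd parity. But the rank of $D$ is odd, because its localized homology has rank one.
\end{proof}

\begin{org}
Section \ref{sec:HFK} defines $\Phi_k$ and reduces its computation to an inequality for a numerical invariant $h$. Section \ref{sec:sharp} determines the effect of suitable crossing changes on $h$. Section \ref{sec:comp} supplies the starting knot, the lattice, and a congruence relating them. We build the knots $K_k$ in Section \ref{sec:knots} and prove Theorem \ref{thm:main} in Section \ref{sec:proof}.
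\end{org}

\section{Knot Floer homology and the homomorphisms $\Phi_k$}\label{sec:HFK}

\subsection{The knot Floer complex}
Let $R=\F[U,V]$, with bigrading $(\gr_U,\gr_V)$ equal to $(-2,0)$ on $U$ and $(0,-2)$ on $V$. A null-homologous knot $\kappa$ in a rational homology sphere $Y$, together with a spin$^c$ structure $\fs$, determines a finitely generated free bigraded complex $CFK(Y,\kappa,\fs)$ over $R$ \cite{OSknots}. Its Alexander grading $(\gr_U-\gr_V)/2$ is integral, and its homology has rank one after $U$ and $V$ are inverted. Connected sum corresponds to tensor product, and reversing the orientation of $Y$ corresponds to dualizing.

Local maps of such complexes are defined as before. We write $C\leq C'$ if there is a local map $C\to C'$, and $C[\epsilon]$ for $C$ with both gradings raised by $\epsilon$. We use two standard facts.
\begin{itemize}
\item \emph{Large surgery} \cite[Section 4]{OSknots}. Let $N$ be large compared with $|j|$ and the genus of $\kappa$. The greatest $\gr_U$ of a nontorsion class of $H_*(CFK(Y,\kappa,\fs))$ in Alexander grading $j$ is $d(Y_N(\kappa),\fs_j)$ plus a constant depending only on $N$ and $j$. Here $\fs_j$ is the usual labeling of spin$^c$ structures on the surgery.
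\item \emph{Torus knots} \cite{OSlens}. The complex of $T_{n,n+1}$ is the minimal free res\-o\-lu\-tion of the ideal generated by
\[ g_j=U^{j(j+1)/2}V^{(n-j)(n-j-1)/2},\qquad 0\leq j<n. \]
\end{itemize}

For $K\subset S^3$, let $\widetilde K$ be the branch set in the double branched cover $\Sigma(K)$. As $H_1(\Sigma(K))$ has odd order, we may label each spin$^c$ structure by the Poincar\'e dual $x$ of its first Chern class. Put
\[ C(K,x)=CFK(\Sigma(K),\widetilde K,x),\qquad C(K)=C(K,0). \]
The deck transformation gives $C(K,x)\simeq C(K,-x)$. Combined with conjugation symmetry, this shows that the orientation of $\widetilde K$ is immaterial.

If $K$ is slice, then $\widetilde K$ bounds a disk in a $\Z_2$-homology ball. Its surgeries are therefore rational homology cobordant to those on the unknot, and the large surgery formula gives $R\leq C(K)$ and $R\leq C(K)^*$. Hence the local class of $C(K)$ is an additive concordance invariant.

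\subsection{Concordance homomorphisms}
Fix an odd $k\geq 3$. Give a bigraded element the weight $-((k-1)\gr_U+\gr_V)/2$ and the parity of its Alexander grading. The ring map
\[ R\to S,\qquad U\mapsto\xi^{k-2}\eta,\quad V\mapsto\eta \]
then preserves degrees, and $\Phi_k(K)=[C(K)\otimes_RS]$ defines a homomorphism $\cC\to\cL_k$. Laurent monomials of positive weight map into $S$. The monomial $u=U^{-1}V^{k-1}$ and its inverse both map to $\omega$.

\begin{lemma}\label{lem:eventually}
If $2[K]=0$ in $\cC$, then $\Phi_k(K)=0$ for all large $k$.
\end{lemma}

\begin{proof}
Let $R_m=\F[V,UV^{-m}]$ and $R_\infty=\bigcup_mR_m$. The monomials of $R_\infty$ are totally ordered by divisibility. If the differential of a complex over $R_\infty$ is nonzero, we may pick an entry dividing all the others and use it to split off a two-generator summand, which is acyclic after localization. So $C(K)\otimes R_\infty$ is locally equivalent to a complex with one generator.

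The bigrading of that generator is an additive invariant of the local class, because $1$ is the only homogeneous unit of $R_\infty$. It therefore vanishes, and there are local maps in both directions between $C(K)\otimes R_\infty$ and $R_\infty$. These are defined over some $R_m$, and $R_m$ maps into $S$ once $k>m+1$.
\end{proof}

\subsection{A numerical invariant}
For $T_{2k,2k+1}$, the ratio $g_j/g_{j-1}=U^jV^{j-2k}$ has weight $k(j-2)$, and $g_2/g_1=u^{-2}$. Let $I_0$ be the fractional ideal generated by the monomials $ug_j/g_1$. Two of its generators are $u$ and $u^{-1}$, and the others have positive weight. Let $I_1=(1,UV^{-1})$. Write $\bI_0,\bI_1$ for the minimal free resolutions of these ideals, and put
\[ \bI=\bI_0\otimes\bI_1^{\otimes k},\qquad \bX=CFK(T_{2,3})^{\otimes k}[2]=u\,\bI_1^{\otimes k}. \]
Define
\[ h(C)=\min\{\epsilon\mid C\leq\bI[\epsilon]\}. \]

\begin{lemma}\label{lem:test}
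We have $h(\bX)\leq0$ and $h(\bX^*)\leq0$. If $K$ has determinant one, $2[K]=0$ and $h(C(K))\leq0$, then $\Phi_k(K)=[\omega S]$.
\end{lemma}

\begin{proof}
The first claim follows from $u^{\pm1}R\leq\bI_0$ and $\bI_1^*\leq R\leq\bI_1$.

For the second, $h(C(K))$ is an even integer since $\Sigma(K)$ is a homology sphere. Multiplying by a power of $UV$ gives $C(K)\leq\bI$. Now $I_0$ maps into $\omega S$ and $I_1$ maps into $S$, so we get a local map $C(K)\otimes S\to\omega S$. Both sides are locally equivalent to their duals, so there is also a local map in the other direction.
\end{proof}

Up to a shift of bigrading, $\bI$ is the complex of $Z=T_{2k,2k+1}\#\,kT_{2,3}$. A local map $C\to\bI[\epsilon]$ is thus a nontorsion cycle of $C^*\otimes CFK(Z)$ in a fixed Alexander grading, with $\gr_U$ equal to a constant minus $\epsilon$. The large surgery formula gives
\begin{equation}\label{eq:hd}
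h(CFK(Y,\kappa,\fs))=d\big(Y_{-N}(\kappa\#-Z),\fs_j\big)+c,
\end{equation}
where $N$, $j$ and $c$ can be chosen to depend only on $k$ and an upper bound for the genus of $\kappa$.

\section{Sharp cobordisms}\label{sec:sharp}

Let $W$ be a negative definite cobordism, built from $2$-handles, from a rational homology sphere $M$ to a rational homology sphere $M'$. For $\fu\in\operatorname{Spin}^c(W)$, put $\sh(\fu)=(c_1(\fu)^2+b_2(W))/4$. By \cite[Section 9]{OSabs},
\begin{equation}\label{eq:d}
d(M',\fu|_{M'})\geq d(M,\fu|_M)+\sh(\fu).
\end{equation}
Call $W$ \emph{sharp} if every spin$^c$ structure on $M'$ has an extension $\fu$ for which equality holds. A composition of sharp cobordisms is sharp.

Let $T_m$ be the connected sum of $m$ right-handed trefoils. We always tie $T_m$ into a knot or a band without changing its framing, and we use the resulting identification of homology groups and spin$^c$ structures.

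Tying a further trefoil into a strand or band of the attaching link preserves sharpness. Indeed, the trefoil can be removed by $-1$ surgery on a small circle having linking number zero with every component. By \eqref{eq:d}, the new $d$-invariants of $M'$ are at most the old ones, while the right side of \eqref{eq:d} is unchanged.

\begin{lemma}\label{lem:knot}
Let $\gamma\subset M$ be a framed knot with negative rational self-linking number. For large $m$, attaching a handle along $\gamma\#T_m$ gives a sharp cobordism.
\end{lemma}

\begin{proof}
We use the surgery formula \cite[Theorem 6.1]{OSrat}, in the absolutely graded form of \cite{HL}. Write $\sU$ for the variable in $CF^-$, and normalize so that $d$ is the top degree of a nontorsion class. Fix $\ft\in\operatorname{Spin}^c(M')$, and list its extensions in order as $\fu_l$, $l\in\Z$. Then $CF^-(M',\ft)$ is the mapping cone of
\[ \bigoplus_{l_0\leq l\leq l_1}A_l\longrightarrow\bigoplus_{l_0\leq l\leq l_1+1}B_l\qquad(l_0\ll0\ll l_1). \]
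Here $B_l=CF^-(M,\fu_l|_M)$, with grading raised by $\sh(\fu_l)$. The complex $A_l$ is a quadrant $\{i\leq0,\ j\leq s_l\}$ in $CFK^\infty$ of the attaching circle. It maps by inclusion to $\{i\leq0\}=B_l$, and by inclusion to $\{j\leq s_l\}$ followed by a homotopy equivalence with $B_{l+1}$. The numbers $s_l$ and $\sh(\fu_l)$ do not depend on $m$. We must show that $d(M',\ft)\leq d_0:=\max_ld(B_l)$.

Let $A_l^0$ be the quadrant for $\gamma$ itself. Up to grading shift there are finitely many of these, so one power $\sU^e$ kills the torsion in every $H_*(\operatorname{Hom}(A_l^0,\F[\sU]))$. Tensoring with the standard map from the complex of $T_m$ to that of the unknot gives a filtered map
\[ \pi\colon CFK^\infty(\gamma\#T_m)\to CFK^\infty(\gamma), \]
which is a homotopy equivalence on each of the two half-planes. The standard map sends the generators at $(p,m-p)$ of degree zero to the generator at $(0,0)$, and kills the other generators. So $\pi$ lowers $i+j$ by $m$. Since $|i-j|$ is bounded on a basis of $CFK^\infty(\gamma)$, for each fixed $l$ we have
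\begin{equation}\label{eq:div}
\pi(A_l)\subset\sU^eA_l^0\quad\text{for large }m.
\end{equation}

Place the generator of $\F[\sU]$ in degree $d_0$, and choose graded chain maps $\beta_l\colon B_l\to\F[\sU]$ that are nonzero on localized homology. As $d(B_l)\to-\infty$ when $|l|\to\infty$, we may take $\beta_l$ divisible by $\sU^e$ outside a finite set of indices independent of $m$. The obstruction to extending the $\beta_l$ over $A_l$ is the sum of the pullbacks of $\beta_l$ and $\beta_{l+1}$. Because $\pi$ is an equivalence on the half-planes, this obstruction has the form $\pi^*(\alpha+\alpha')$, where $\alpha,\alpha'$ are nontorsion classes of the same degree in $H_*(\operatorname{Hom}(A_l^0,\F[\sU]))$. That module has rank one, so $\alpha+\alpha'$ is torsion.

If $\beta_l$ and $\beta_{l+1}$ are divisible by $\sU^e$, then so is $\alpha+\alpha'$, and it vanishes. For the finitely many other $l$, its pullback vanishes for large $m$ by \eqref{eq:div}. We obtain a graded chain map $CF^-(M',\ft)\to\F[\sU]$ that is nonzero on localized homology. Hence $d(M',\ft)\leq d_0$.
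\end{proof}

\begin{lemma}\label{lem:band}
Let $F\subset M$ be a once-punctured torus, viewed as a disk with two bands, and give $\mu=\partial F$ a negative framing $-p$. If $T_m$ is tied into one of the bands, with $m$ large, then attaching a handle along $\mu$ gives a sharp cobordism.
\end{lemma}

\begin{proof}
Let $\mu(m,n)$ be the result of tying $T_m$ into the band and lowering the framing of the band by $n$. Let $M(m,n)$ be $-p$ surgery on this knot.

We first show that the cobordism is sharp for some pair $(m,n)$ with $n\geq0$. Let $\ell$ be the closed core of the modified band, pushed off $F$ and given the surface framing. For large $n$, its self-linking number $f$ is very negative. Every $\fs\in\operatorname{Spin}^c(M)$ has an extension $\fu$ over the handle along $\ell$ with $c_1^2=c^2/f$ and $|c|\leq1$. The other structures with the same restriction to the surgered manifold $M_\ell$ have $c_1^2=(c+2jf)^2/f$ for nonzero integers $j$, and these tend uniformly to $-\infty$ as $n\to\infty$. Taking first $n$ and then $m$ large, Lemma \ref{lem:knot} gives
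\[ d(M_\ell,\fu|_{M_\ell})=d(M,\fs)+\sh(\fu). \]
In $M_\ell$, the surface $F$ compresses to a disk. So the same handle gives a negative definite cobordism from $M(m,n)$ to $M_\ell\#S^3_{-p}(O)$, where $O$ is the unknot. The grading shifts are unchanged, as $\ell$ misses $F$. Now \eqref{eq:d} yields
\[ d(M(m,n),\fs_j)\leq d(M,\fs)+d(S^3_{-p}(O),j) \]
for all $j$. The trace of $-p$ surgery on $O$ is sharp, so this proves sharpness for $(m,n)$.

Next we trade a twist for trefoils. Let $b$ be a small circle around the band. It is null-homologous in $M(m,n)$. By Lemma \ref{lem:knot}, for large $m'$ the result $M''$ of $-1$ surgery on $b\#T_{m'}$ has the same $d$-invariants as $M(m,n)$. Slide the band over this surgery curve, in the direction that cancels the linking number of the curve with the core of the band. This ties $T_{m'}$ into the band and changes the framing of the band by $-1+2=1$. Thus $M''$ is also $-1$ surgery on a null-homologous knot in $M(m+m',n-1)$. By \eqref{eq:d},
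\[ d(M(m+m',n-1),\fs_j)\leq d(M'',\fs_j)=d(M(m,n),\fs_j). \]
So sharpness passes from $(m,n)$ to $(m+m',n-1)$. Repeat until $n=0$.
\end{proof}

We now return to $h$. Suppose the handles of $W$ are attached along curves having linking number zero with a null-homologous knot $\kappa\subset M$. Attach them instead to $M_{-N}(\kappa\#-Z)$, and call the resulting cobordism $W^*$. Then $\operatorname{Spin}^c(W^*)=\operatorname{Spin}^c(W)\times\Z_N$, compatibly with restrictions and with $\sh$. So \eqref{eq:hd} and \eqref{eq:d} give
\begin{equation}\label{eq:h}
h(CFK(M',\kappa,\fu|_{M'}))\geq h(CFK(M,\kappa,\fu|_M))+\sh(\fu).
\end{equation}

Let $K'\subset S^3$ be a knot, and $\ell$ a framed knot with $\lk(\ell,K')=0$. Plumb the framing annulus of $\ell$ to an untwisted annulus along a small meridian of $K'$. This gives a once-punctured torus $F$. We call $\partial F$, with framing $-1$, the \emph{crossing circle} of $\ell$. Compressing $F$ along the meridian shows that $\partial F$ bounds a disk meeting $K'$ twice, so surgery on it is a crossing change.

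\begin{proposition}\label{prop:sharp}
Let $J$ be obtained from $K'$ by surgery on the crossing circles $\gamma_1,\dots,\gamma_n$ of disjoint knots $\ell_1,\dots,\ell_n$. Let $W$ be the cobordism from $\Sigma(K')$ to $\Sigma(J)$ given by their $2n$ lifts, and suppose that $W$ is negative definite. After each $\ell_j$ is replaced by $\ell_j\#T_m$, with $m$ large, we have
\[ h(C(J,\ft))=\max_{\fu|_{\Sigma(J)}=\ft}\Big(h\big(C(K',\fu|_{\Sigma(K')})\big)+\sh(\fu)\Big) \]
for every $\ft$.
\end{proposition}

\begin{proof}
Fix a Seifert surface for $K'$, tie the trefoils in balls disjoint from it, and remove its intersections with the $\gamma_j$ by tubing. This bounds the genus of $J$, and hence of $\widetilde J$, independently of $m$. One $N$ therefore serves in \eqref{eq:hd} for all $m$, and it suffices to make $W^*$ sharp.

The preimage of the torus $F_j$ is a plumbing of three annuli. Their cores are a meridian of $\widetilde K'$ and the two lifts $\ell_j',\ell_j''$ of $\ell_j$. Its boundary consists of the two lifts $\gamma_j',\gamma_j''$ of $\gamma_j$. Deleting the band along $\ell_j''$ leaves a once-punctured torus, so the two edges of this band lie on different boundary components.

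Slide $\gamma_j''$ over $\gamma_j'$ across this band, and pull the resulting curve $\mu_j$ back out of the band. The framing of $\gamma_j'$ differs from the surface framing by one twist, which we place elsewhere. If $\gamma_j'$ is ignored, then $\mu_j$ is the boundary of the once-punctured torus, one of whose bands follows $\ell_j'$. Only $\gamma_j'$ still passes through the deleted band, so tying a knot there adds a local knot to $\gamma_j'$.

Attach the handles in the order $\mu_1,\gamma_1',\dots,\mu_n,\gamma_n'$. At each stage the framing is negative, since $W^*$ is negative definite. For the moment, allow different numbers of trefoils in the $2n$ lifted bands. Use Lemma \ref{lem:band} to choose the number in $\ell_j'$ so that the handle along $\mu_j$ is sharp. Then use Lemma \ref{lem:knot} to choose the number in $\ell_j''$ so that the handle along $\gamma_j'$ is sharp. Neither choice affects an earlier handle, so the composite is sharp. Increasing all $2n$ numbers to a common value preserves sharpness.
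\end{proof}

\section{Computations}\label{sec:comp}

From now on, $k$ is an odd multiple of $3$. Let $\bH^r$ denote the hyperbolic linking form on $\Z_{15}^{2r}$. By Witt's theorem at the primes $3$ and $5$, its isometries act transitively on the isotropic elements of order $15$.

\begin{lemma}\label{lem:seed}
There are a knot $K_0$, whose double branched cover has linking form $\bH^r$ for some $r\geq2$, and an isotropic element $a$ of order $15$, such that $C(K_0,a)\otimes C(K_0,0)^*$ is locally equivalent to $\bX$ or $\bX^*$.
\end{lemma}

\begin{proof}
Let $K$ be the trefoil $T$ or the figure-eight knot $E$. Then $\widetilde K$ is a genus one fibered knot in a lens space. Its knot Floer homology has total rank one in each of the Alexander gradings $\pm1$, and by the deck symmetry these generators lie in the spin structure. For $x\neq0$, the homology is thus supported in Alexander grading zero. It follows that $C(K,x)\simeq R[d(\Sigma(K),x)]$.

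Grigsby \cite{Grigsby} showed that $\widehat{HFK}(\Sigma(K),\widetilde K,0)\cong\widehat{HFK}(K)$ for two-bridge knots. So $C(T,0)$ has three generators, in Alexander gradings $1,0,-1$. The outer two have Maslov gradings of the same parity. Since the vertical and horizontal homologies have rank one, symmetry forces $C(T,0)$ to be the complex of one of the two trefoils, shifted by $d(\Sigma(T),0)$. The correction terms of $\Sigma(T)$ are $\pm(\frac12,-\frac16,-\frac16)$. Hence, for $x\neq0$, the $k$th tensor power of $C(T,x)\otimes C(T,0)^*$ is
\[ CFK(T_{2,3})^{\otimes k}[\pm2k/3]\quad\text{or its dual.} \]
Note that $2k/3\equiv2\pmod4$.

The non-spin correction terms of $\Sigma(E)=L(5,2)$ take both values $\pm\frac25$. Also $C(E,0)^{\otimes2}$ is locally trivial, because $E\#E$ is slice. So the tenth tensor power of $C(E,x)\otimes C(E,0)^*$ is locally equivalent to $R[\pm4]$, and we may choose the sign by choosing $x\neq0$.

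Let $K_0$ be the sum of $r$ copies of $T\#E\#-T\#-E$, with $r$ large. Its linking form is $\bH^r$. Take $a$ to be a generator on $k$ of the summands $T$, to be constant and nonzero on each of one or more groups of ten summands $E$, and to be zero elsewhere. Then $a$ is isotropic of order $15$. We can choose the groups so that the total shift in the display becomes $2$.
\end{proof}

For a nondegenerate symmetric integer matrix $G$, let $D(G)=G^{-1}\Z^n/\Z^n$ be its discriminant group, with the usual $\Q/\Z$-valued form. Let $A$ be a Hermitian matrix over $\Z[t^{\pm1}]$ with $A(1)$ unimodular. The constant coefficient of $x^*Ay$ makes $(\Z[t]/(t^2-1))^n$ an integral lattice, of odd determinant $\det A(1)\det A(-1)$. Setting $t=-1$ identifies its discriminant group with $D(A(-1))$, and multiplies the form by $2$.

Given a positive definite $n\times n$ integer matrix $Q\equiv I\pmod4$, put
\[ \widehat Q=I+\tfrac14(2-t-t^{-1})(Q-I),\qquad \bQ=\frac12\begin{pmatrix}I+Q&I-Q\\ I-Q&I+Q\end{pmatrix}. \]
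Thus $\widehat Q(1)=I$, $\widehat Q(-1)=Q$, and $\bQ$ is the lattice associated to $\widehat Q$. For $x\in D(Q)$, define
\[ \delta(x)=\max\{(2n-c^2)/4\mid c\text{ is a characteristic covector of }\bQ\text{ in the class }x\}. \]
This function is even, and is unchanged if $Q$ is replaced by $Q\oplus I$.

\begin{lemma}\label{lem:lattice}
Given $r$ and a real number $H$, there is such a matrix $Q$ with $D(Q)\cong\bH^r$, and an isotropic $b\in D(Q)$ of order $15$, such that $\delta(x)\leq\delta(b)-H$ for all $x\neq\pm b$.
\end{lemma}

\begin{proof}
Choose a prime $q>5$ with $3q^2/2\geq H$. Let $\Gamma$ be a positive definite even unimodular lattice of rank at least $\max(4q^2,2r+2)$, whose nonzero vectors have square at least $(15q)^2\cdot4q^2$. The Barnes-Wall lattices provide examples \cite{CS}. Put $L_0=\Z e\oplus\Gamma$, where $e^2=1$.

Choose $w\in\Gamma$ with $w^2\equiv-1\pmod{q^2}$, and form the Kneser neighbor
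\[ L_1=\{x\in L_0\mid x\cdot(e+w)\equiv0\bmod q\}+\Z\,\frac{e+w}{q}. \]
It is unimodular, and $L_1\cap\Q e$ is generated by $y_0=qe$. We have $L_1/225L_1=L_0/225L_0$. Choose $r$ orthogonal hyperbolic pairs $(x_j,x_j')$ in $\Gamma/225\Gamma$. Let $v_1,\dots,v_r\in L_1$ reduce to $e+x_1-\frac12x_1',\ x_2,\dots,x_r$, so that all $v_i\cdot v_j$ are divisible by $225$. Define
\[ L=\{x\in L_1\mid x\cdot v_j\equiv0\bmod15\text{ for all }j\}. \]
Its dual is $L^\#=L_1+\sum_j\Z v_j/15$. In $L^\#/L$, the subgroup $L_1/L$ and the span of the $v_j/15$ are isotropic copies of $\Z_{15}^r$ that pair perfectly. So $L^\#/L\cong\bH^r$. The class of $y_0$ is isotropic, and has order $15$ because $y_0\cdot v_1\equiv q\pmod{15}$.

The $\Gamma$-components of the $v_j$ are independent modulo $3$ and modulo $5$, so $L^\#\cap\Q e=\Z y_0$. Since $L^\#\subset\frac1{15q}L_0$, every $y\in L^\#$ other than $0$ and $\pm y_0$ satisfies $y^2\geq4q^2$.

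Over the $2$-adic integers, $L$ agrees with $L_0$. The latter lies in the genus of the standard lattice, being odd, positive definite and unimodular. As $GL_n(\Z)\to GL_n(\Z/4)$ is onto, $L$ has a basis with Gram matrix $Q\equiv I\pmod4$. Let $\nu(y)$ count the basis vectors that pair evenly with $y\in L^\#$. The vector $y_0$ is characteristic, so $\nu(y_0)=0$. Also $\nu(0)=n\geq4q^2$. Thus $y^2+\nu(y)$ equals $q^2$ at $\pm y_0$ and is at least $4q^2$ elsewhere.

A characteristic covector of $\bQ$ is a pair $c=(c_1,c_2)$ of vectors with odd entries. Let $y\in L^\#$ have pairings $(c_1-c_2)/2$ with the basis. Then $c$ lies in the class $2[y]$, and
\[ c^2=2\,\big|\tfrac12(c_1+c_2)\big|^2+2y^2. \]
Corresponding entries of $(c_1+c_2)/2$ and $(c_1-c_2)/2$ have opposite parity. So the least value of $c^2$ for a given $y$ is $2(\nu(y)+y^2)$. The lemma follows with $b=2[y_0]$.
\end{proof}

Let $\Lambda=\Z[s^{\pm1}]$, with $t=s^2$ and with the involution $\bar s=-s^{-1}$. Evaluating at $s=i$ turns conjugate transposition into ordinary transposition over $\Z[i]$.

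\begin{lemma}\label{lem:congruence}
Let $A_0$ be a Hermitian matrix over $\Z[t^{\pm1}]$ such that $A_0(1)$ is diagonal with entries $\pm1$. Suppose $D(A_0(-1))\cong\bH^r\cong D(Q)$ with $r\geq2$, and let $a$ and $b$ be isotropic elements of order $15$ in these two groups. After adding diagonal entries $\pm1$ to $A_0$ and $+1$ to $Q$, there is $P\in GL_n(\Lambda)$ such that
\[ P^*A_0P\equiv\widehat Q\pmod{(t-1)^2(t+1)}, \]
and such that the isomorphism $\theta\colon D(Q)\otimes\Z[i]\to D(A_0(-1))\otimes\Z[i]$ induced by $P(i)$ takes $(1+i)b$ to $a$.
\end{lemma}

\begin{proof}
We work at $s=i$, then modulo $t^2-1$, and finally modulo $(t-1)^2(t+1)$.

An isometry between the discriminant forms of two integral lattices is induced by an isometry of the lattices, once diagonal entries $\pm1$ are added to both \cite{Wall,DM}. Use this to compare $A_0(-1)$ and $Q$ with $G=\left(\begin{smallmatrix}0&15I_r\\15I_r&0\end{smallmatrix}\right)$, sending both $a$ and $b$ to the class of $e_1/15$. After stabilizing, we obtain $P_0\in GL_n(\Z)$, factoring through a stabilization of $G$, with
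\[ P_0^TA_0(-1)P_0=A_1(-1),\qquad A_1=\widehat Q\oplus\operatorname{diag}(\pm1). \]
Choose $B\in SL_r(\Z[i])$ congruent to $I$ modulo $2$ and to $\operatorname{diag}((1+i)^{-1},1+i,1,\dots,1)$ modulo $15$. Insert the automorphism $B\oplus(B^T)^{-1}$ of $G$ in the middle of $P_0$. This gives $P_i\in GL_n(\Z[i])$ satisfying the same equation, congruent to $P_0$ modulo $2$, and taking $(1+i)b$ to $a$.

For each of $A_0$ and $A_1$, the values at $t=1$ and $t=-1$ agree modulo $2$, and their diagonals agree modulo $4$. The same is therefore true of $P_0^TA_0(1)P_0$ and $A_1(1)$. For a suitable strictly upper triangular integer matrix $Y$, the matrix $P_+=P_0(I+2Y)$ then satisfies $P_+^TA_0(1)P_+\equiv A_1(1)\pmod4$. Define $P_-\in GL_n(\Z)$ by
\[ P_-^TA_0(1)P_+=A_1(1). \]
Then $P_-\equiv P_+\pmod4$ and $P_i\equiv P_+\pmod2$. These congruences ensure that $P_+,P_-,P_i$ are the values at $s=1,-1,i$ of a matrix $\bar P$ over $\Z[s]/(s^4-1)$. Checking at these three values, we see that $\bar P$ is invertible and that $\bar P^*A_0\bar P=A_1$.

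The cyclic group of order four has trivial Whitehead group \cite{Higman}. After a further stabilization, $\bar P$ is thus a product of elementary matrices and a diagonal matrix with entries $\pm s^j$. So it lifts to $P\in GL_n(\Lambda)$. Since $s\bar s=-1$, multiplying suitable columns of $P$ by $s$ changes the added entries $-1$ of $A_1$ to $+1$, without affecting $\theta$. Absorb the added entries into $Q$. We now have
\[ P^*A_0P=\widehat Q+\Theta, \]
where $\Theta$ is Hermitian, with entries in $\mathfrak a=(t-t^{-1})$.

Put $\mathfrak b=(t-1)\mathfrak a$, so that $\mathfrak a^2\subset\mathfrak b$. The determinants $\det(P^*A_0P)=\pm\det A_0$ and $\det\widehat Q$ are symmetric Laurent polynomials in $t$ that agree at $t=\pm1$. Hence they agree modulo $\mathfrak b$. Since $\widehat Q\equiv I$ modulo $t-1$, this says that $\tr\Theta\in\mathfrak b$. Changing one diagonal entry of $\Theta$ modulo $\mathfrak b$, we may assume $\tr\Theta=0$.

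Every skew-Hermitian element of $\Lambda$ has the form $f-\bar f$, so every Hermitian element of $\mathfrak a$ has the form $g+\bar g$ with $g\in\mathfrak a$. Thus $\Theta=\Xi+\Xi^*$, where $\Xi$ is upper triangular, has trace zero and has entries in $\mathfrak a$. Modulo $\mathfrak b$,
\[ (I-\Xi)^*(\widehat Q+\Theta)(I-\Xi)\equiv\widehat Q. \]
Over $\Lambda/\mathfrak b$, the matrix $I-\Xi$ is triangular with determinant one. It is therefore a product of elementary matrices, and lifts to $GL_n(\Lambda)$. Multiplying $P$ by this lift gives the required congruence and leaves $P(i)$ unchanged.
\end{proof}

\section{Realizing matrices by knots}\label{sec:knots}

\begin{proposition}\label{prop:knots}
For every positive odd multiple $k$ of $3$, there is a strongly negative amphichiral knot $K_k$ with $\Delta_{K_k}=1$ and $\Phi_k(K_k)=[\omega S]$.
\end{proposition}

We use a symmetric version of Levine's surgery construction \cite{Levine65}; compare \cite{BF} for the realization of matrices by crossing changes. The square root of $t$ associated to an amphichiral symmetry goes back to Hartley-Kawauchi \cite{HK}; see also \cite{BC}.

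Let $\rho(p)=-p$ on $\R^3\cup\{\infty\}$, and let $O$ be the vertical axis together with $\infty$. In cylindrical coordinates on the infinite cyclic cover of $S^3\setminus O$, the involution $\rho$ lifts to
\[ s(\varrho,\vartheta,z)=(\varrho,\vartheta+\pi,-z). \]
This map reverses orientation, and $s^2=t$ generates the deck group. Consider a framed link $\alpha\sqcup\rho\alpha$ whose components have linking number zero with $O$, and whose framings are preserved by $\rho$. Choose lifts $\tilde\alpha_j$ of the components of $\alpha$. The \emph{matrix} of the link has entries
\[ \lambda(\alpha_i,\alpha_j)=\sum_{p\in\Z}\lk(\tilde\alpha_i,s^{-p}\tilde\alpha_j)\,s^p, \]
with framings used for self-linking. It is Hermitian over $\Lambda$.

Any enlargement of this matrix to a bigger Hermitian matrix is realized by adding components. To see this, start with small unknots, and make finger moves together with their images under $\rho$. Such a move changes an off-diagonal entry by any chosen $\pm s^p$, or a diagonal entry by any $\pm(s^p+\bar s^{\,p})$ with $p\neq0$. Framings supply the constant terms on the diagonal.

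\begin{proof}[Proof of Proposition \ref{prop:knots}]
Take $K_0$ and $a$ from Lemma \ref{lem:seed}. An unknotting sequence presents $K_0$ as the image of $O$ under $\pm1$ surgery on an unlink $\beta$, whose components have linking number zero with $O$. Place $\beta$ in the upper half-space. Surgery on $\beta\cup\rho\beta$ turns $O$ into $K'=K_0\#-K_0$.

The matrix $A_0$ of this link has entries in $\Z[t^{\pm1}]$, and $A_0(1)$ is diagonal with entries $\pm1$. We have
\[ H_1(\Sigma(K_0))=D(A_0(-1)),\qquad H_1(\Sigma(K'))=D(A_0(-1))\otimes\Z[i], \]
and under these identifications
\begin{equation}\label{eq:sum}
C(K',x+ix')\simeq C(K_0,x)\otimes C(K_0,x')^*.
\end{equation}
Let $H$ be the maximum of $h$ over these finitely many complexes. Choose $Q$ and $b$ by Lemma \ref{lem:lattice}, and then $P$ and $\theta$ by Lemma \ref{lem:congruence}. The stabilization of $A_0$ is realized by adding small unknots to $\beta$. Put $A=P^*A_0P$.

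\emph{The knot.} The Hermitian matrix $\left(\begin{smallmatrix}A&I\\I&0\end{smallmatrix}\right)$ is invertible over $\Lambda$. Change the first $n$ basis vectors so that its upper left block becomes $A_0$. Since $A_0$ is invertible modulo $t-1$, we can add combinations of these vectors to the last $n$ so as to reach
\[ \Omega=\begin{pmatrix}A_0&(t-1)B\\(t^{-1}-1)B^*&A_2\end{pmatrix}. \]
The Schur complement of the upper left block is still $-A^{-1}$. As $A\equiv I$ modulo $(t-1)^2$, it follows that
\[ A_2=-I+(t-1)(t^{-1}-1)A_3 \]
for a Hermitian matrix $A_3$.

Add framed curves $\ell=\ell_1\cup\dots\cup\ell_n$ so that $\beta\cup\ell$ has matrix $\left(\begin{smallmatrix}A_0&B\\B^*&A_3\end{smallmatrix}\right)$. Let $\gamma$ be the union of their crossing circles. With suitable choices of lifts and orientations, $\tilde\gamma_j$ is homologous to $(t-1)\tilde\ell_j$ inside the preimage of the torus $F_j$. Since $\gamma_j$ has framing $-1$ relative to $F_j$, the link $\beta\cup\gamma$ has matrix $\Omega$. This remains true if we tie $T_m$ into each $\ell_j$ and its mirror image into each $\rho\ell_j$. We fix $m$ below.

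The components of $\gamma\cup\rho\gamma$ bound disjoint disks that miss $\beta\cup\rho\beta$. So surgery on $\gamma$ turns $K'$ into a knot $J\subset S^3$, and further surgery on $\rho\gamma$ gives a knot $K=K_k\subset S^3$. The involution $\rho$ extends over the full surgery, so $K$ is strongly negative amphichiral. Its Alexander module is presented by the invertible matrix $\Omega$, so $\Delta_K=1$.

\emph{The double covers.} Attach $2$-handles to $B^4$ along the lifts to $\Sigma(O)=S^3$ of $\beta\cup\rho\beta$, then of $\gamma$, and then of $\rho\gamma$. This gives $4$-manifolds $X'\subset X_J\subset X_K$ with boundaries $\Sigma(K')$, $\Sigma(J)$ and $\Sigma(K)$. The intersection form of $X_K$ is the constant coefficient of the form $\Omega$ over $\Lambda/(s^4-1)$.

Undo the change of basis that produced $\Omega$. This preserves the sublattices $H_2(X')$ and $H_2(X_J)$. Modulo $s^4-1$ we have $A\equiv\widehat Q$, which involves only even powers of $s$. Separating the even and odd translates of the basis therefore gives
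\[ H_2(X_K)=\begin{pmatrix}\bQ&I\\I&0\end{pmatrix}\oplus-\begin{pmatrix}\bQ&I\\I&0\end{pmatrix},\qquad H_2(X_J)=\begin{pmatrix}\bQ&I\\I&0\end{pmatrix}\oplus-\bQ, \]
and $H_2(X')=\bQ\oplus-\bQ$. A characteristic covector thus determines classes $x,x'\in D(Q)$, one for each summand of $H_2(X')$. It restricts to $\theta(x+ix')$ on $\Sigma(K')$, and we label its restriction to $\Sigma(J)$ by $x'$.

The orthogonal complement of $\bQ$ in $\left(\begin{smallmatrix}\bQ&I\\I&0\end{smallmatrix}\right)$ is spanned by the columns of $\left(\begin{smallmatrix}I\\-\bQ\end{smallmatrix}\right)$ and has form $-\bQ$. A characteristic covector $(c,w)$ has $w$ even, and takes the values $c-\bQ w$ on these columns. As $w$ varies, these values run through all characteristic covectors of $\bQ$ in the class of $c$.

Hence the cobordism from $\Sigma(K')$ to $\Sigma(J)$ is negative definite. All of its spin$^c$ structures extend over $X_J$, and the largest value of $\sh$ for a given pair $(x,x')$ is $\delta(x)$. Choose $m$ by Proposition \ref{prop:sharp}, so that
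\[ h(C(J,x'))=\max_{x\in D(Q)}\Big(h\big(C(K',\theta(x+ix'))\big)+\delta(x)\Big). \]
The same calculation in the second summand shows that the cobordism from $\Sigma(J)$ to $\Sigma(K)$ is positive definite. Reverse it and apply \eqref{eq:h} to get
\[ h(C(J,x'))\geq h(C(K))+\delta(x'). \]

Taking $x'=b$, we conclude that
\[ h(C(K))\leq\max_{x\in D(Q)}\Big(h\big(C(K',\theta(x+ib))\big)+\delta(x)-\delta(b)\Big). \]
The terms with $x\neq\pm b$ are nonpositive by the choice of $H$. For the other two, $\theta(b+ib)=a$ and $\theta(-b+ib)=ia$. By \eqref{eq:sum} and Lemma \ref{lem:seed}, the corresponding complexes are locally equivalent to $\bX$ and $\bX^*$, in some order. The first part of Lemma \ref{lem:test} now gives $h(C(K))\leq0$. Since $K$ is negative amphichiral, $2[K]=0$, and the second part gives $\Phi_k(K)=[\omega S]$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

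\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:eventually}, we can choose odd multiples $k_1<k_2<\cdots$ of $3$ inductively, so that $\Phi_{k_j}(K_{k_i})=0$ whenever $i<j$. Consider a nonempty sum of distinct knots $K_{k_i}$, and let $j$ be the largest index that occurs. By Proposition \ref{prop:knots}, $\Phi_{k_j}$ takes this sum to $[\omega S]$. By Proposition \ref{prop:odd}, the sum does not lie in $2\cC$.

The knots $K_{k_i}$ therefore form a basis of a subgroup $\mathcal T\cong\Z_2^\infty$ of $\cC_\Delta$, and $\mathcal T$ injects into the vector space $\cC/2\cC$. A linear projection onto its image gives a retraction $\cC\to\mathcal T$.

Kim-Park \cite{KimPark} construct a subgroup $\mathcal F\cong\Z^\infty$ of $\cC_\Delta$, generated by cables of the Whitehead double of the trefoil, that is split off by the slope changes of $\Upsilon$. These homomorphisms are defined on all of $\cC$, so $\cC=\mathcal F\oplus\mathcal G$ for some subgroup $\mathcal G$. All torsion lies in $\mathcal G$. In particular $\mathcal T\subset\mathcal G$, and the retraction above splits $\mathcal T$ off $\mathcal G$. Thus $\mathcal F\oplus\mathcal T\subset\cC_\Delta$ is a summand of $\cC$ isomorphic to $\Z^\infty\oplus\Z_2^\infty$.
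\end{proof}

\end{document}
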